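\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}

\title{Fields and their lattices of subfields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{12F20, 14E05, 06B05, 12F10}
\keywords{Lattices of subfields, transcendental extensions, reconstruction of fields, valuations}

\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\sfrak}{\mathfrak{s}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\smin}{\smallsetminus}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\PGL}{\operatorname{PGL}}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\phi}{\varphi}

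\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{maintheorem*}{Main Theorem}

\begin{document}

\begin{abstract}
  We prove that a field extension of transcendence degree at least two is determined by its lattice of intermediate fields, and that every isomorphism of such lattices comes from a unique isomorphism of fields.
  For algebraically closed fields of characteristic zero, this also holds in transcendence degree one.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K|k$ be an extension of fields.
Its intermediate fields form a complete lattice
\[ \Lcal(K|k) := \{ M \ | \ k \subset M \subset K \}, \]
whose meet is the intersection and whose join is the compositum.

An isomorphism of extensions induces an isomorphism of these lattices, and one may ask for a converse.
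There is none for algebraic extensions, since all quadratic extensions have the same lattice.
The corresponding problem for groups goes back to Baer~\cite{Baer}, who solved it for abelian groups of torsion-free rank at least two; see~\cite{Schmidt} for its later history.
For fields, the best published result that we know follows from the work of Evans-Hrushovski~\cite{EH1,EH2} and Gismatullin~\cite[Theorem 4.2]{Gis}.
It requires $\trdeg(K|k) \geq 5$, and it recovers the perfect closure of $K$ together with the algebraic closure of $k$ inside it.

We solve the problem for all extensions of transcendence degree at least two.
\begin{maintheorem*}
  Let $K|k$ and $K'|k'$ be field extensions with $\trdeg(K|k) \geq 2$.
  Then every isomorphism $\Lcal(K|k) \cong \Lcal(K'|k')$ is induced by a unique isomorphism of fields $K \cong K'$ which maps $k$ onto $k'$.
  The same holds for $\trdeg(K|k) = 1$, provided that $K$ and $K'$ are algebraically closed of characteristic zero.
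\end{maintheorem*}
The two assertions are Theorems~\ref{theorem:main} and~\ref{theorem:closed}.
In the first one, the base field may be finite or imperfect, it need not be algebraically closed in $K$, and $K$ need not be finitely generated.
Thus any field of absolute transcendence degree at least two is determined by its lattice of subfields, and any variety of dimension at least two is determined birationally by the ordered set of its rational quotients.

The theorems of~\cite{EH2,Gis} use only the relatively algebraically closed subfields, so our result does not contain them.
However, those subfields cannot detect inseparable extensions, and for $\trdeg(K|k) \le 2$ their lattice is determined by its cardinality.
Bogomolov-Tschinkel~\cite{BT2} and Cadoret-Pirutka~\cite{CP} do reconstruct function fields of transcendence degree two from algebraic dependence, but they are also given the group $K^{\times}/k^{\times}$.
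In transcendence degree one, the closest earlier result is that of L\"udtke~\cite{Lue}, who recovers the function field $E|k$ of a curve over an algebraically closed field from the topological group $\Aut(\overline{E}|k)$ and its subgroup $\Aut(\overline{E}|E)$.
Corollary~\ref{corollary:compact_open} shows that, in characteristic zero, the inclusions among the compact open subgroups can replace the group law.

The main step is to recognize \emph{elements} of $K$ in the lattice, see Theorem~\ref{theorem:simple}.
We encode an algebraically independent pair $(x,y)$ by the five subfields generated by
\[ x, \quad y, \quad \frac{x}{y}, \quad \frac{1-x}{1-y}, \quad \frac{x(1-y)}{y(1-x)}, \]
the arguments in the five-term relation for the dilogarithm.
The idea of encoding a pair by five subfields is due to Evans-Hrushovski~\cite{EH2}, who use a different five-tuple and recognize it through the group configuration theorem.
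We recognize ours inside $k(x,y)$, from the incidences between lines and a quadric surface, and its symmetries then yield the field operations.
In transcendence degree one we use Kummer theory and valuations instead.
We do not know what happens in the remaining cases of transcendence degree one, such as $\Cbb(t)|\Cbb$.

\section{Notation and preliminaries}

Throughout, $K|k$ and $K'|k'$ are field extensions.
The words \emph{algebraic}, \emph{transcendental} and \emph{independent} refer to the base field $k$ or $k'$, unless another field is named.
We write $\tilde k$ for the algebraic closure of $k$ in $K$, and $K^{\tr} := K \smin \tilde k$.

\subsection{Projectivities}

A \emph{projectivity} is an order isomorphism
\[ \phi : \Lcal(K|k) \to \Lcal(K'|k'). \]
It preserves arbitrary intersections and composita.
We say that $\phi$ is \emph{induced} by an isomorphism $\Phi : K \to K'$ if $\phi M = \Phi(M)$ for all $M \in \Lcal(K|k)$.
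This includes the condition $\Phi(k) = k'$.
We fix a projectivity $\phi$ for the rest of the paper.

\begin{lemma}\label{lemma:invariants}
  Let $M \subset N$ be elements of $\Lcal(K|k)$.
  Then $N|M$ is finitely generated, resp.~finite, resp.~algebraic, resp.~of transcendence degree at least $n$, if and only if $\phi N|\phi M$ is.
\end{lemma}
\begin{proof}
  The extension $N|M$ is finitely generated if and only if every subset of $\Lcal(N|M)$ with join $N$ has a finite subset with join $N$.
  A finitely generated extension is finite if and only if its lattice has no infinite descending chain, because a transcendental $t$ gives the chain $M(t^{2^{i}})$.
  An extension is algebraic if and only if its finitely generated subextensions are finite.
  Finally, $\trdeg(N|M) \geq n$ means that $\Lcal(N|M)$ contains a chain of $n$ successive non-algebraic extensions.
\end{proof}

\subsection{Simple subfields}

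We call $M \in \Lcal(K|k)$ \emph{simple} if $M = k(x)$ for some $x \in K^{\tr}$.
We need the following extension of L\"uroth's theorem, which is valid over every field; see~\cite{Igusa} and~\cite[Chapter 1]{Schinzel}.

\begin{fact}\label{fact:luroth}
  If $x$ and $y$ are independent, then every intermediate field of $k(x,y)|k$ of transcendence degree one is simple.
\end{fact}

A generator of a simple subfield is determined by a few smaller subfields.

\begin{lemma}\label{lemma:marking}
  Let $u,v \in K^{\tr}$ satisfy $k(u) = k(v)$, and let $n \geq 2$ be invertible in $k$.
  If $k(u^{n}) = k(v^{n})$ and $k((1-u)^{n}) = k((1-v)^{n})$, then $u = v$.
\end{lemma}
\begin{proof}
  The places of $k(u)$ which ramify over $k(u^{n})$ are $u = 0$ and $u = \infty$, and those which ramify over $k((1-u)^{n})$ are $u = 1$ and $u = \infty$.
  So $u$ and $v$ have the same pole, and then they take the values $0$ and $1$ at the same places.
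  As $v$ is a fractional linear function of $u$, this forces $u = v$.
\end{proof}

\begin{lemma}\label{lemma:criterion}
  Assume that $K|k$ is not algebraic.
  \begin{enumerate}
    \item Let $\Phi : K \to K'$ be a field embedding such that $\Phi(k) = k'$ and $\phi k(x) = k'(\Phi x)$ for all $x \in K^{\tr}$.
          Then $\Phi$ is an isomorphism which induces $\phi$.
    \item At most one isomorphism induces $\phi$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  If $M$ is not algebraic, then each of its algebraic elements is a difference of two transcendental ones, so $M$ is the join of its simple subfields.
  Hence $\phi M = \Phi(M)$.
  Taking $M = K$ shows that $\Phi$ is surjective.
  If $M$ is algebraic, then $M = M(x) \cap \tilde k$ for any $x \in K^{\tr}$, while $\phi \tilde k = \Phi(\tilde k)$ by Lemma~\ref{lemma:invariants}.
  This proves (1).

  For (2), let $\Psi$ be an automorphism of $K$ which maps every element of $\Lcal(K|k)$ onto itself.
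  Lemma~\ref{lemma:marking} gives $\Psi x = x$ for all $x \in K^{\tr}$, and so $\Psi$ is the identity.
\end{proof}

\subsection{Generic homomorphisms}

Recall from Neumann~\cite{Neumann} that a group is never a finite union of cosets of subgroups of infinite index.

\begin{lemma}\label{lemma:generic_group}
  Let $G,G'$ be abelian groups and $N$ a proper subgroup of $G$.
  For each $a \in G \smin N$, let $H_{a}$ be a subgroup of infinite index in $G$ which contains $N$ and $a$.
  Suppose that $f : G \smin N \to G'$ satisfies $f(z+a) = f(z) + f(a)$ whenever $a \notin N$ and $z \notin H_{a}$.
  Then $f$ extends to a homomorphism $G \to G'$.
\end{lemma}
\begin{proof}
  Let $a,b,a+b \notin N$, and choose $z$ outside $H_{a}$, $H_{a+b}$ and $-a + H_{b}$.
  Then
  \[ f(z) + f(a+b) = f(z+a+b) = f(z+a) + f(b) = f(z) + f(a) + f(b), \]
  so that $f(a+b) = f(a) + f(b)$.

  Next, let $a \in G$.
  We claim that $f(z+a) - f(z)$ takes the same value for all $z$ with $z, z+a \notin N$.
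  For $a \notin N$, this value is $f(a)$.
  For $a \in N$ and $z,w,z+w \notin N$, we have
  \[ f(z+a) + f(w) = f(z+w+a) = f(z) + f(w+a). \]
  Any two choices of $z$ can be compared with a third one in this way, which proves the claim.
  Define $f(a)$ to be this common value.
  Additivity at a pair $a,b \in G$ follows by choosing $z$ with $z, z+a, z+a+b \notin N$.
\end{proof}

\begin{lemma}\label{lemma:generic_field}
  Assume that $\trdeg(K|k) \geq 2$.
  Let $\Phi : K^{\tr} \to K'^{\times}$ be a map which satisfies $\Phi(x+y) = \Phi x + \Phi y$ and $\Phi(xy) = \Phi x \cdot \Phi y$ for all independent $x,y$.
  Then $\Phi$ extends to a field embedding $K \to K'$.
\end{lemma}
\begin{proof}
  For $a \in K^{\tr}$, let $H_{a}$ be the algebraic closure of $k(a)$ in $K$.
  This is an infinite proper subfield, so $K/H_{a}$ and $K^{\times}/H_{a}^{\times}$ are infinite.
  By Lemma~\ref{lemma:generic_group}, $\Phi$ has an additive extension $\Phi^{+}$ to $K$ and a multiplicative extension $\Phi^{\times}$ to $K^{\times}$.
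  For $c \in \tilde k^{\times}$ and independent $z,w$, the identity $(z+c) w = zw + cw$ gives
  \[ \Phi(z+c) \cdot \Phi w = \Phi z \cdot \Phi w + \Phi^{\times}(c) \cdot \Phi w. \]
  Hence $\Phi^{\times}(c) = \Phi(z+c) - \Phi z = \Phi^{+}(c)$, and the two extensions agree.
\end{proof}

\section{Pentagons}

\subsection{Complements}

Let $x,y \in K$ be independent and put $F := k(x,y)$.
Write $\Ncal$ for the set of $M \in \Lcal(F|k)$ such that
\[ \trdeg(M|k) = 1, \qquad M \cdot k(x) = M \cdot k(y) = F. \]
Two elements of $\Ncal$ will be called \emph{adjacent} if their compositum is $F$.

We identify $F$ with the function field of $Q := \Pbb^{1} \times \Pbb^{1}$.
The vector space $V$ spanned by $1,x,y,xy$ embeds $Q$ as a smooth quadric in $\Pbb^{3}$, and we regard $V$ as the space of linear forms on $\Pbb^{3}$.
This embedded quadric depends only on the fields $k(x)$ and $k(y)$.
The lines contained in $Q$ are the fibres of its two projections.

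A line $\ell \subset \Pbb^{3}$ will be called \emph{admissible} if it is defined over $k$ and not contained in $Q$.
If such a line has the equations $A = B = 0$ with $A,B \in V$, we put $F_{\ell} := k(A/B)$.

\begin{lemma}\label{lemma:lines}
  The map $\ell \mapsto F_{\ell}$ is a bijection from the set of admissible lines onto $\Ncal$.
\end{lemma}
\begin{proof}
  By Fact~\ref{fact:luroth}, every subfield of transcendence degree one has the form $k(A/B)$, with $A,B \in k[x,y]$ coprime.
  Its generators are the fractional linear functions of $A/B$, so it determines the span of $A$ and $B$.
  We have $k(x,A/B) = F$ if and only if $\max(\deg_{y} A, \deg_{y} B) = 1$, and similarly with $x$ and $y$ exchanged.
  So $\Ncal$ corresponds to the two-dimensional subspaces of $V$ whose elements have no common factor and which lie neither in $k[x]$ nor in $k[y]$.
  A common factor would be $x-a$ or $y-a$ with $a \in k$.
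  The excluded subspaces are therefore exactly those which vanish on a line of $Q$.
\end{proof}

\begin{lemma}\label{lemma:adjacent}
  Let $\ell_{1},\ell_{2}$ be distinct admissible lines.
  Then $F_{\ell_{1}}$ and $F_{\ell_{2}}$ are adjacent if and only if $\ell_{1}$ and $\ell_{2}$ meet in a point of $Q$.
\end{lemma}
\begin{proof}
  Suppose first that the lines meet in a point $p$.
  Choose a basis $A,B,C,D$ of $V$ such that $\ell_{1}$ is given by $A = C = 0$ and $\ell_{2}$ by $B = C = 0$, and let $q$ be the equation of $Q$ in this basis.
  The compositum is $k(A/C,B/C)$, and $F$ is generated over it by $D/C$.
  The polynomial $q(a,b,1,d)$ is irreducible.
  Its degree in $d$ is two if $p \notin Q$, and it is one if $p \in Q$ because $Q$ is smooth at $p$.
  This degree is the degree of $F$ over the compositum.

  Now suppose that the lines are skew, with equations $A_{i} = B_{i} = 0$, and let $q$ be the equation of $Q$ in the basis $A_{1},B_{1},A_{2},B_{2}$.
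  The field $F$ is generated by $s = A_{1}/B_{1}$, $t = A_{2}/B_{2}$ and $u = B_{1}/B_{2}$, and the relation among them is
  \[ q(su,u,t,1) = 0. \]
  This polynomial is prime in $k[s,t,u^{\pm 1}]$, which is the coordinate ring of the open set $B_{1} B_{2} \neq 0$ in $\Pbb^{3}$.
  Its constant term $q(0,0,t,1)$ and its $u^{2}$-coefficient $q(s,1,0,0)$ are nonzero, since neither line lies in $Q$.
  Hence it is irreducible of degree two in $u$, and $[F : k(s,t)] = 2$.
\end{proof}

\subsection{Detecting points}

For $p \in Q(k)$, let $\Ncal_{p}$ be the set of all $F_{\ell}$ with $\ell$ an admissible line through $p$.
A \emph{clique} is a subset of $\Ncal$ whose elements are pairwise adjacent.

\begin{lemma}\label{lemma:cliques}
  The map $p \mapsto \Ncal_{p}$ is a bijection from $Q(k)$ onto the set of maximal cliques with more than three elements.
  For distinct $p,p' \in Q(k)$, the set $\Ncal_{p} \cap \Ncal_{p'}$ is empty if $p$ and $p'$ have a coordinate in common, and otherwise its only element is $F_{\ell}$ for the line $\ell = pp'$.
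\end{lemma}
\begin{proof}
  By Lemma~\ref{lemma:adjacent}, each $\Ncal_{p}$ is a clique.
  At least seven lines over $k$ pass through $p$, and exactly two of them lie in $Q$, so $\Ncal_{p}$ has at least five elements.

  Consider a clique which contains three lines without a common point.
  They are the sides of a triangle with vertices on $Q$, and each side meets $Q$ only in its two vertices.
  Any line of the clique must contain a vertex on each of the three sides.
  It therefore contains two vertices, and is itself a side.
  Thus a clique with more than three elements lies in some $\Ncal_{p}$.

  The last assertion holds because the line $pp'$ lies in $Q$ exactly when $p$ and $p'$ have a coordinate in common.
  It also shows that no $\Ncal_{p}$ is contained in another one.
\end{proof}

\subsection{Transporting pentagons}

The \emph{pentagon} of an independent pair $(x,y)$ is the ordered five-tuple of subfields
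\[ \Pcal(x,y) := \left( k(x), \ k(y), \ k\Bigl(\frac{x}{y}\Bigr), \ k\Bigl(\frac{1-x}{1-y}\Bigr), \ k\Bigl(\frac{x(1-y)}{y(1-x)}\Bigr) \right). \]
Put $p_{0} = (0,0)$, $p_{1} = (1,1)$ and $p_{\infty} = (\infty,\infty)$.
The last three entries of $\Pcal(x,y)$ are the fields attached to the lines $p_{0}p_{\infty}$, $p_{1}p_{\infty}$ and $p_{0}p_{1}$, in this order.
Thus the pentagon determines the quadric $Q$ and these three points, and hence it determines the pair $(x,y)$.

For an independent pair $(x',y')$ in $K'$, we write
\[ (x,y) \leadsto (x',y') \]
if $\phi$ maps $\Pcal(x,y)$, entry by entry, to $\Pcal(x',y')$.

\begin{proposition}\label{proposition:pentagon}
  Let $x,y \in K$ be independent, and assume that $\phi k(x)$ and $\phi k(y)$ are simple.
  Then there is a unique pair $(x',y')$ such that $(x,y) \leadsto (x',y')$.
  Moreover, one has either $(x,1/y) \leadsto (x',1/y')$ or $(x,1/y) \leadsto (1/x',y')$.
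\end{proposition}
\begin{proof}
  By Lemma~\ref{lemma:invariants}, generators of $\phi k(x)$ and $\phi k(y)$ are independent.
  Let $Q'$ and $\Ncal'$ be the objects attached to these two fields.
  Then $\phi$ restricts to a bijection $\Ncal \to \Ncal'$ which preserves adjacency in both directions.
  Lemma~\ref{lemma:cliques} provides a bijection $\pi : Q(k) \to Q'(k')$ with $\phi(\Ncal_{p}) = \Ncal'_{\pi p}$.
  Two points share a coordinate if and only if their images do.
  When they do not, $\phi$ maps the field of the line joining them to the field of the line joining their images.

  In particular, no two of $\pi p_{0}$, $\pi p_{1}$, $\pi p_{\infty}$ share a coordinate.
  So there are generators $x'$ of $\phi k(x)$ and $y'$ of $\phi k(y)$ in which these points are $(0,0)$, $(1,1)$, $(\infty,\infty)$.
  This gives $(x,y) \leadsto (x',y')$, and the uniqueness was noted above.

  The only points which share a coordinate with both $(0,0)$ and $(\infty,\infty)$ are $(0,\infty)$ and $(\infty,0)$.
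  So, in the coordinates just chosen, $\pi$ either fixes these two points or exchanges them.
  Now $\Pcal(x,1/y)$ is attached to the ordered triple $(0,\infty)$, $(1,1)$, $(\infty,0)$, while $\Pcal(1/x,y)$ is attached to the same triple in reverse order.
  The two cases yield the two alternatives in the statement.
\end{proof}

\begin{lemma}\label{lemma:symmetries}
  A relation $(x,y) \leadsto (x',y')$ remains true if any one of the substitutions
  \[ (x,y) \mapsto (y,x), \quad (1-x,1-y), \quad (1/x,1/y), \quad (x,x/y) \]
  is applied to both sides.
\end{lemma}
\begin{proof}
  Over any field, these substitutions permute the entries of the pentagon by $(12)$, $(34)$, $(45)$ and $(23)(45)$, respectively.
  For the last substitution, the new fourth and fifth entries are generated by
  \[ \frac{y-x}{y(1-x)} = 1 - \frac{x(1-y)}{y(1-x)} \qquad \text{and} \qquad \frac{y-x}{1-x} = 1 - \frac{1-y}{1-x}. \]
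  The other verifications are immediate.
\end{proof}

\subsection{Detecting elements}

The next lemma will show that $x'$ does not depend on $y$.

\begin{lemma}\label{lemma:powers}
  If $(x,y) \leadsto (x',y')$, then for every $n \geq 1$ one has
  \[ \phi k(x^{n}) = k'(x'^{n}), \qquad \phi k((1-x)^{n}) = k'((1-x')^{n}). \]
\end{lemma}
\begin{proof}
  Suppose that $(x,z) \leadsto (X,Z)$.
  By Proposition~\ref{proposition:pentagon}, the pair $(x,1/z)$ goes to $(X,1/Z)$ or to $(1/X,Z)$.
  Applying the last substitution of Lemma~\ref{lemma:symmetries}, we obtain $(x,xz) \leadsto (X^{\varepsilon},(XZ)^{\varepsilon})$ for some $\varepsilon = \pm 1$.
  By induction, for each $n$ there is a sign $\varepsilon$ such that
  \[ (x,x^{n}y) \leadsto (x'^{\varepsilon},(x'^{n}y')^{\varepsilon}). \]
  For either sign, $\phi k(x^{n}y) = k'(x'^{n}y')$.
  Since $k(x^{n})$ is algebraically closed in $k(x^{n},y)$, we have
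  \[ k(x^{n}) = k(x) \cap \bigl( k(y) \cdot k(x^{n}y) \bigr), \]
  and likewise in $K'$.
  This proves the first formula.
  The second is the first one for the relation $(1-x,1-y) \leadsto (1-x',1-y')$.
\end{proof}

\begin{theorem}\label{theorem:simple}
  Assume that $\trdeg(K|k) \geq 2$ and that $\phi k(x)$ is simple for every $x \in K^{\tr}$.
  Then $\phi$ is induced by an isomorphism of fields.
\end{theorem}
\begin{proof}
  Given $x \in K^{\tr}$, choose $y$ such that $x,y$ are independent, and let $(x,y) \leadsto (x',y')$.
  By Lemmas~\ref{lemma:powers} and~\ref{lemma:marking}, the element $x'$ is the same for all choices of $y$.
  We denote it by $\Phi x$.
  It is transcendental, and $\phi k(x) = k'(\Phi x)$.

  The first substitution of Lemma~\ref{lemma:symmetries} shows that $(x,y) \leadsto (\Phi x,\Phi y)$ for every independent pair.
  The other three substitutions then give
  \[ \Phi(1-x) = 1 - \Phi x, \qquad \Phi(1/x) = 1/\Phi x, \qquad \Phi(x/y) = \Phi x/\Phi y. \]
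  Hence $\Phi(xy) = \Phi x \cdot \Phi y$ for independent $x,y$.
  The two factors in $x - y = x \cdot (1 - y/x)$ are independent as well, so $\Phi(x-y) = \Phi x - \Phi y$.
  Replacing $x$ by $x+y$, we see that $\Phi$ is additive on independent pairs.
  By Lemma~\ref{lemma:generic_field}, it extends to a field embedding $\Phi : K \to K'$.

  In view of Lemma~\ref{lemma:criterion}, it remains to show that $\Phi(k) = k'$.
  Fix an independent pair $x,y$.
  For $c \in k$, the element $\Phi c = \Phi(x+c) - \Phi x$ lies in $\phi k(x)$, and for the same reason it lies in $\phi k(y)$.
  The intersection of these two fields is $k'$.

  Conversely, let $c' \in k'$.
  Proposition~\ref{proposition:pentagon} applies to $\phi^{-1}$ and the pair $(\Phi x + c',\Phi y)$.
  It gives a pair $(u,v)$ with $k(u) = k(x)$ and $(u,v) \leadsto (\Phi x + c',\Phi y)$.
  Thus $\Phi(u-x) = c'$.
  As $\Phi$ maps transcendental elements to transcendental elements, $u - x \in k(x)$ must lie in $k$.
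\end{proof}

\section{Quadratic extensions and valuations}

In this section, $k$, $K$, $k'$, $K'$ are algebraically closed of characteristic zero, and $\trdeg(K|k) = 1$.
A \emph{function field} is a finitely generated element $E \neq k$ of $\Lcal(K|k)$.
Its image $E' := \phi E$ is a function field in $K'$, by Lemma~\ref{lemma:invariants}.
A \emph{place} of $E$ is a normalized discrete valuation which is trivial on $k$.

\subsection{Detecting quadratic extensions}

The following lemma combines two classical results on groups, due to Ore~\cite{Ore} and Scorza~\cite{Scorza}.

\begin{lemma}\label{lemma:biquadratic}
  Let $E$ be a function field, and let $L_{1},L_{2},L_{3}$ be proper finite extensions of $E$ in $K$.
  The following are equivalent:
  \begin{enumerate}
    \item The $L_{i}$ are the three quadratic subextensions of a biquadratic extension of $E$.
    \item Every $M \in \Lcal(K|E)$ such that $\Lcal(K|M)$ is distributive contains one of the $L_{i}$.
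  \end{enumerate}
\end{lemma}
\begin{proof}
  By Ore's theorem, a finite group is cyclic if and only if its subgroup lattice is distributive.
  So $\Gal(K|M)$ is procyclic if $\Lcal(K|M)$ is distributive.
  The converse holds because the closed subgroups of a procyclic group form a product of chains.
  Therefore (2) says that $\Gal(K|E)$ is the union of the three subgroups $\Gal(K|L_{i})$, and this clearly follows from (1).

  Assume (2).
  Passing to a finite quotient, we have a finite group $G$ which is the union of three proper subgroups $H_{i}$.
  As these overlap, one of them, say $H_{1}$, has index two.
  The sets $H_{2} \smin H_{1}$ and $H_{3} \smin H_{1}$ cover $G \smin H_{1}$, and each has at most $|G|/4$ elements.
  So $H_{2}$ and $H_{3}$ have index two, and these two sets are disjoint.
  The product of the three sign characters is then trivial on $G \smin H_{1}$, hence on $G$.
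  This gives (1).
\end{proof}

Put $V_{E} := E^{\times}/E^{\times 2}$.
Every quadratic extension of $E$ lies in a biquadratic one.
By Lemma~\ref{lemma:biquadratic}, both kinds of extensions are preserved by $\phi$ and $\phi^{-1}$, and we obtain an isomorphism of groups
\[ \kappa_{E} : V_{E} \to V_{E'}, \qquad \phi E(\sqrt{f}) = E'\bigl(\sqrt{\kappa_{E}(f)}\bigr). \]
Since $\phi$ preserves composita, these isomorphisms commute with the maps $V_{E} \to V_{L}$ attached to inclusions $E \subset L$ of function fields.

\subsection{Detecting coordinates}

\begin{lemma}\label{lemma:rational}
  A function field $E$ is simple if and only if $E'$ is simple.
\end{lemma}
\begin{proof}
  The involutions in $\Aut(E|k)$ correspond to the subfields over which $E$ is quadratic, and the Klein four-groups correspond to the subfields over which $E$ is biquadratic.
  So $\phi$ preserves the following condition: $\Aut(E|k)$ contains an involution, and each of its involutions lies in infinitely many Klein four-groups.

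  This condition holds in genus zero, since every involution is conjugate to $x \mapsto -x$, which commutes with each $x \mapsto c/x$.
  It fails in genus one, where $-1$ has a finite centralizer, and in higher genus, where $\Aut(E|k)$ is finite.
\end{proof}

\begin{lemma}\label{lemma:coordinate}
  For every $x \in K \smin k$, there exist a generator $x'$ of $\phi k(x)$ and an isomorphism of fields $\sigma_{x} : k \to k'$ such that
  \[ \kappa_{k(x)}(x-a) = x' - \sigma_{x}(a) \]
  modulo squares, for all $a \in k$.
\end{lemma}
\begin{proof}
  Put $E = k(x)$.
  Sending a function to the set of places where it has odd order identifies $V_{E}$ with the group of finite subsets of $\Pbb^{1}(k)$ of even size, under symmetric difference.
  The field $E(\sqrt{f})$, for a nonsquare $f$, is simple exactly when this set has two elements.
  So $\kappa_{E}$ restricts to a bijection on two-element sets, by Lemma~\ref{lemma:rational}.

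  Two distinct two-element sets meet if and only if their sum has two elements.
  Moreover, an infinite family of pairwise meeting two-element sets has a common point.
  Hence there is a bijection $\pi$ from the places of $E$ to those of $E'$ such that $\kappa_{E}(\{a,b\}) = \{\pi a,\pi b\}$.
  Choose the generator $x'$ so that $\pi : \Pbb^{1}(k) \to \Pbb^{1}(k')$ fixes $0$, $1$ and $\infty$.

  Let $\iota$ be an involution of $E|k$ with fixed field $E_{0}$, and let $\iota'$ be the involution of $E'$ with fixed field $\phi E_{0}$.
  Every set in the image of $V_{E_{0}} \to V_{E}$ is a union of two-element orbits of $\iota$.
  Each such orbit occurs: take a function in $E_{0}$ whose divisor is the place below that orbit minus a branch point.
  The same is true for $\iota'$, and so $\pi \iota \pi^{-1} = \iota'$ as permutations of places.
  Since involutions generate $\PGL_{2}(k)$ and $\PGL_{2}(k')$, conjugation by $\pi$ maps the first group onto the second.

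  The nontrivial translations are the elements whose only fixed point is $\infty$.
  Thus $\pi$ conjugates translation by $a$ to translation by $\pi a$, which means that $\pi$ is additive on $k$.
  Using the elements which fix $0$ and $\infty$, we see in the same way that it is multiplicative.
  We take $\sigma_{x} := \pi|_{k}$, and note that $x - a$ corresponds to the set $\{a,\infty\}$.
\end{proof}

\subsection{Detecting valuations}

The next lemma is a special case of the construction of valuations from flag functions, due to Bogomolov~\cite{Bog} and Bogomolov-Tschinkel~\cite{BT1}; compare also the rigid elements of~\cite{AEJ}.
The case we need has a short proof, which we include.

\begin{lemma}\label{lemma:flag}
  Let $E$ be a function field and $\chi : E^{\times} \to \Zbb/2$ a nonzero homomorphism.
  Suppose that, for each $f \in E \smin k$, the function on $\Pbb^{1}(k)$ given by $a \mapsto \chi(f-a)$ and $\infty \mapsto 0$ is constant outside at most one point.
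  Then $\chi$ is the reduction modulo $2$ of a unique place of $E$.
\end{lemma}
\begin{proof}
  Note that $\chi$ is trivial on $k^{\times}$.
  We first show that every nonzero finite-dimensional $k$-subspace $W \subset E$ has a proper subspace outside of which $\chi$ is constant.
  We call that constant the \emph{generic value} of $W$.
  For $\dim W \le 2$ this follows from the hypothesis, and for $\dim W \geq 3$ we use induction.

  Suppose that two distinct hyperplanes of $W$ have the generic value $c$.
  A general two-dimensional subspace of $W$ meets them in two distinct lines on which $\chi = c$, so it has the generic value $c$.
  As the Grassmannian is irreducible, this can happen for only one $c$.
  On the other hand, if $W \cap \chi^{-1}(c)$ spans $W$, then subsets of it span two distinct hyperplanes, and these have the generic value $c$.
  So one of the two sets $W \cap \chi^{-1}(c)$ lies in a proper subspace, as required.

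  By iteration, $W$ has a filtration $W = W_{0} \supsetneq W_{1} \supsetneq \cdots \supsetneq 0$ such that $\chi$ is constant on each $W_{i} \smin W_{i+1}$.
  We say that the elements of this set have \emph{level} $i$.
  Put
  \[ \sfrak := \{ f \in E^{\times} \ | \ \chi(f) = 1, \ \chi(1+f) = 0 \}. \]
  If $\chi(f) = 1$, then one of $f$ and $1/f$ lies in $\sfrak$.
  If $f \in \sfrak$ and $u,uf \in W \smin \{0\}$, then $uf$ has a higher level than $u$.
  Indeed, the levels differ because $\chi(uf) \neq \chi(u)$.
  If $uf$ had the lower one, then $u + uf$ would have the same level as $uf$, contradicting $\chi(1+f) \neq \chi(f)$.

  We claim that $\sfrak$ generates a proper ideal of $k[\sfrak]$.
  Otherwise, $1$ is a $k$-linear combination of nonempty products of elements of $\sfrak$.
  Let $W$ be the span of $1$ and of all initial segments of these products.
  Each product then has a higher level than $1$, which is impossible.

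  By Chevalley's extension theorem, there is a place $v$ of $E$ which is positive on $\sfrak$.
  Then $v(f) \neq 0$ whenever $\chi(f) = 1$.
  So $\chi$ factors through $v$, and being nonzero it is $v$ modulo $2$.
  Uniqueness follows from weak approximation.
\end{proof}

\begin{proposition}\label{proposition:curves}
  Under the assumptions of this section, $\phi$ is induced by an isomorphism of fields.
\end{proposition}
\begin{proof}
  For each $f \in K \smin k$, choose $f'$ and $\sigma_{f}$ as in Lemma~\ref{lemma:coordinate}.
  Let $E$ be a function field and $v'$ a place of $E'$.
  The nonzero homomorphism $\chi := v' \circ \kappa_{E}$, with values in $\Zbb/2$, satisfies
  \[ \chi(f-a) = v'(f' - \sigma_{f}(a)) \bmod 2 \]
  for $f \in E \smin k$ and $a \in k$.
  The right-hand side is constant in $a$ if $v'$ is a pole of $f'$, and otherwise it vanishes for all but at most one $a$.
  So Lemma~\ref{lemma:flag} shows that $\chi$ comes from a unique place $v$ of $E$.
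  The same argument applies to $\phi^{-1}$, and hence $v \leftrightarrow v'$ is a bijection between the places of $E$ and those of $E'$.

  Fix $f \in E \smin k$.
  For all but finitely many $v$, the function $f$ is regular at $v$, one has $v(f - f(v)) = 1$, and $f'$ is regular at $v'$.
  For such $v$, the order of $f' - \sigma_{f}(f(v))$ at $v'$ is odd and nonnegative.
  Therefore
  \begin{equation}\label{equation:values}
    f'(v') = \sigma_{f}(f(v)) \quad \text{for all but finitely many $v$.}
  \end{equation}

  Let $f,g \in E \smin k$, and put $\tau := \sigma_{f}^{-1} \sigma_{g}$.
  We claim that $\tau$ is the identity.
  Apply $\sigma_{f}^{-1}$ to the coefficients of the irreducible polynomial relating $f'$ and $g'$.
  By~\eqref{equation:values}, the resulting irreducible polynomial $R(X,Y)$, which involves $Y$, satisfies $R(f(v),\tau(g(v))) = 0$ for almost all $v$.
  Let $C \subset k^{2}$ be the curve defined by the relation between $f$ and $g$.
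  The set
  \[ \{ (a,b,c) \in k^{3} \ | \ (a,b) \in C, \ R(a,c) = 0 \} \]
  has dimension at most one, and its projection to the last two coordinates contains almost all points $(b,\tau b)$.
  So the Zariski closure of the graph of $\tau$ is a proper closed subgroup of $(k^{2},+)$.
  In characteristic zero such a subgroup is a linear subspace, and this one contains $(1,1)$.
  This proves the claim.

  Any two elements of $K$ lie in a common function field, so all the $\sigma_{f}$ equal one isomorphism $\sigma$.
  Define $\Phi f := f'$ for $f \notin k$, and $\Phi a := \sigma(a)$ for $a \in k$.
  By~\eqref{equation:values}, every $f \in E$ satisfies $(\Phi f)(v') = \sigma(f(v))$ for almost all $v$.
  An element of $E'$ is determined by its values at almost all places, so $\Phi$ is additive and multiplicative on each $E$, and hence on $K$.
  Lemma~\ref{lemma:criterion} now applies.
\end{proof}

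\section{Main results}

We return to arbitrary extensions $K|k$ and $K'|k'$.

\subsection{The relative case}

\begin{theorem}\label{theorem:main}
  Assume that $\trdeg(K|k) \geq 2$.
  Then every projectivity $\phi : \Lcal(K|k) \to \Lcal(K'|k')$ is induced by a unique isomorphism $K \to K'$.
\end{theorem}
\begin{proof}
  Let $x \in K^{\tr}$, choose $y$ such that $x,y$ are independent, and put $F := k(x,y)$ and $F' := \phi F$.
  By Lemma~\ref{lemma:invariants}, we have $\trdeg(F'|k') = 2$.
  The projectivity
  \[ \phi^{-1} : \Lcal(F'|k') \to \Lcal(F|k) \]
  maps each simple subfield to a subfield of $k(x,y)$ of transcendence degree one, and the latter is simple by Fact~\ref{fact:luroth}.
  By Theorem~\ref{theorem:simple}, this projectivity is induced by an isomorphism $\Psi : F' \to F$.
  Hence $\phi k(x) = k'(\Psi^{-1} x)$ is simple.

  As $x$ was arbitrary, Theorem~\ref{theorem:simple} applies to $\phi$ itself.
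  The uniqueness is Lemma~\ref{lemma:criterion}(2).
\end{proof}

\subsection{The algebraically closed case}

\begin{theorem}\label{theorem:closed}
  Assume that $K$ and $K'$ are algebraically closed of characteristic zero, and that $\trdeg(K|k) = 1$.
  Then every projectivity $\phi : \Lcal(K|k) \to \Lcal(K'|k')$ is induced by a unique isomorphism $K \to K'$.
\end{theorem}
\begin{proof}
  The projectivity $\phi$ restricts to a projectivity between the lattices of fields containing the algebraic closures of $k$ and $k'$.
  By Proposition~\ref{proposition:curves}, this restriction is induced by an isomorphism $K \to K'$, which we use to identify the two fields.
  So $k$ and $k'$ have the same algebraic closure $\tilde k$ in $K$, and $\phi$ fixes every field containing $\tilde k$.
  We will show that $k = k'$ and that $\phi$ is the identity.

  Let $x \in K^{\tr}$.
  For each $f \in k(x) \smin k$, we have
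  \[ \phi k(f) \cdot \tilde k = \phi \tilde k(f) = \tilde k(f). \]
  In particular, $\tilde k(x)$ is Galois over $\phi k(x)$.
  Any element $\tau$ of the Galois group preserves $\tilde k$ and fixes $\phi k(f)$ pointwise, so it preserves $\tilde k(f)$.
  Taking $f = x^{2}$ and $f = (1-x)^{2}$, and using Lemma~\ref{lemma:marking} over $\tilde k$, we find that $\tau x = x$.
  Hence $x \in \phi k(x)$.
  The same holds for $x + c$ with $c \in k$, and therefore $k(x) \subset \phi k(x)$.
  Intersecting with $\tilde k$ gives $k \subset k'$.

  The same argument for $\phi^{-1}$ gives $k' \subset k$ and $k(x) \subset \phi^{-1} k(x)$.
  Thus $k = k'$ and $\phi k(x) = k(x)$ for all $x \in K^{\tr}$.
  We conclude by Lemma~\ref{lemma:criterion}.
\end{proof}

In the following corollary, automorphism groups carry the topology of pointwise convergence.

\begin{corollary}\label{corollary:compact_open}
  Let $K|k$ and $K'|k'$ be extensions of algebraically closed fields of characteristic zero, both of transcendence degree one.
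  Then every order isomorphism between the sets of compact open subgroups of $\Aut(K|k)$ and $\Aut(K'|k')$ is given by conjugation by a unique isomorphism $K \to K'$ which maps $k$ onto $k'$.
\end{corollary}
\begin{proof}
  A compact subgroup has finite orbits, so it is the Galois group of $K$ over its fixed field, and it is open exactly when that field is finitely generated over $k$.
  Thus the compact open subgroups correspond to the function fields in $K$, with inclusions reversed.
  Each element of $\Lcal(K|k)$ is the directed union of its finitely generated subextensions.
  Hence the given order isomorphism extends uniquely to a projectivity, and Theorem~\ref{theorem:closed} applies.
\end{proof}

\subsection{The absolute case}

Write $\Lcal(K)$ for the lattice of all subfields of $K$.
The next statement is Theorems~\ref{theorem:main} and~\ref{theorem:closed} with the prime fields as base fields.

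\begin{corollary}
  Let $K$ be a field of absolute transcendence degree at least two, and let $K'$ be any field.
  Then the natural map
  \[ \operatorname{Isom}(K,K') \to \operatorname{Isom}(\Lcal(K),\Lcal(K')) \]
  is bijective.
  This is also true if $K$ and $K'$ are algebraically closed of characteristic zero and $K$ is not algebraic over $\Qbb$.
\end{corollary}

For example, the lattices $\Lcal(\Rbb)$ and $\Lcal(\Qbb_{p})$ have no nontrivial automorphisms.

\subsection{The finitely generated case}

Let $X$ be an integral variety over $k$.
A \emph{rational quotient} of $X$ is a dominant rational map from $X$ to an integral variety over $k$, taken up to birational equivalence of the target.
Ordered by factorization, the rational quotients form the lattice $\Lcal(k(X)|k)$.
Theorem~\ref{theorem:main} therefore has the following geometric form.

\begin{corollary}
  Let $X$ and $X'$ be integral varieties over arbitrary fields $k$ and $k'$, with $\dim X \geq 2$.
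  Every order isomorphism between their sets of rational quotients is induced by a unique pair consisting of an isomorphism $\sigma : k \to k'$ and a birational map $X \otimes_{k,\sigma} k' \dashrightarrow X'$ over $k'$.
  In particular, for $n \geq 2$ one has
  \[ \Aut \Lcal(k(x_{1},\ldots,x_{n})|k) \cong \operatorname{Bir}(\Pbb^{n}_{k}) \rtimes \Aut(k). \]
\end{corollary}

\begin{thebibliography}{99}

\bibitem{AEJ}
J.~K. Arason, R.~Elman and B.~Jacob, \emph{Rigid elements, valuations, and realization of Witt rings}, J. Algebra \textbf{110} (1987), 449--467.

\bibitem{Baer}
R.~Baer, \emph{The significance of the system of subgroups for the structure of the group}, Amer. J. Math. \textbf{61} (1939), 1--44.

\bibitem{Bog}
F.~Bogomolov, \emph{Abelian subgroups of Galois groups}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{55} (1991), no.~1.

\bibitem{BT1}
F.~Bogomolov and Y.~Tschinkel, \emph{Commuting elements in Galois groups of function fields}, Motives, polylogarithms and Hodge theory, Part I, International Press, 2002, 75--120.

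\bibitem{BT2}
F.~Bogomolov and Y.~Tschinkel, \emph{Milnor $K_{2}$ and field homomorphisms}, Surveys in differential geometry XIII, International Press, 2009, 223--244.

\bibitem{CP}
A.~Cadoret and A.~Pirutka, \emph{Reconstructing function fields from Milnor K-theory}, Algebra Number Theory \textbf{15} (2021), 2261--2288.

\bibitem{EH1}
D.~M. Evans and E.~Hrushovski, \emph{Projective planes in algebraically closed fields}, Proc. London Math. Soc. (3) \textbf{62} (1991), 1--24.

\bibitem{EH2}
D.~M. Evans and E.~Hrushovski, \emph{The automorphism group of the combinatorial geometry of an algebraically closed field}, J. London Math. Soc. (2) \textbf{52} (1995), 209--225.

\bibitem{Gis}
J.~Gismatullin, \emph{Combinatorial geometries of field extensions}, Bull. Lond. Math. Soc. \textbf{40} (2008), 789--800.

\bibitem{Igusa}
J.~Igusa, \emph{On a theorem of Lueroth}, Mem. Coll. Sci. Univ. Kyoto Ser. A Math. \textbf{26} (1951), 251--253.

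\bibitem{Lue}
M.~L\"udtke, \emph{A birational anabelian reconstruction theorem for curves over algebraically closed fields in arbitrary characteristic}, Israel J. Math. \textbf{227} (2018); arXiv:1706.01713.

\bibitem{Neumann}
B.~H. Neumann, \emph{Groups covered by permutable subsets}, J. London Math. Soc. \textbf{29} (1954), 236--248.

\bibitem{Ore}
O.~Ore, \emph{Structures and group theory II}, Duke Math. J. \textbf{4} (1938), 247--269.

\bibitem{Schinzel}
A.~Schinzel, \emph{Polynomials with special regard to reducibility}, Cambridge University Press, 2000.

\bibitem{Schmidt}
R.~Schmidt, \emph{Subgroup lattices of groups}, de Gruyter, 1994.

\bibitem{Scorza}
G.~Scorza, \emph{I gruppi che possono pensarsi come somma di tre loro sottogruppi}, Boll. Un. Mat. Ital. \textbf{5} (1926), 216--218.

\end{thebibliography}

\end{document}
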